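# A proof of Gaifman's conjecture on relatively categorical theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if a countable complete theory is categorical over a predicate $P$, then every model of the theory of $P$ is the $P$-part of a model. This settles a problem of Gaifman from 1974. We also show that relative categoricity holds exactly when every model is constructible over its $P$-part, that it follows from relative categoricity in the cardinals $\aleph_n$, and that it is absolute.

## 1. Introduction

Let $T$ be a complete theory with quantifier elimination in a countable relational language $\mathcal L$. Let $P$ be a unary predicate defining an infinite set. Write $P(M)$ for the substructure of $M$ on $P$, and $T^P$ for its theory.

The theory $T$ is *relatively categorical* if every isomorphism $P(M_1)\to P(M_2)$ extends to an isomorphism $M_1\to M_2$. It is *relatively $\kappa$-categorical* if this holds whenever $|P(M_i)|=\kappa$. It has the *Gaifman property* if every model of $T^P$ is $P(M)$ for some $M\models T$.

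**Gaifman's conjecture** ([Ga], in the formulation of [P2, Conjecture 1.3]). Every relatively categorical theory has the Gaifman property.

### Previous results

The conjecture was known in these cases:

- models are rigid over $P$ (Gaifman);
- $T$ is the theory of an abelian group with a distinguished subgroup (Hodges [Ho2]);
- models are almost internal to $P$ (Pillay [P2]).

Without extra hypotheses, existence was known for models of $T^P$ of size at most $\aleph_1$ [P2, Proposition 1.13].

Continuing [PS], Shelah [Sh2] obtained the Gaifman property from the stronger assumption that $T$ remains relatively categorical in forcing extensions. Usvyatsov [Us] obtained it from full stability over $P$. Shelah and Usvyatsov [SU] obtained it from $n$-stability over $P$ for all $n$. The conjecture itself is recorded as open in [SU], [P2] and [Zh].

### New results

**Theorem A.** If $T$ is relatively categorical, then $T$ has the Gaifman property. Moreover, for $M_1,M_2\models T$, every elementary embedding $P(M_1)\to P(M_2)$ extends to an elementary embedding $M_1\to M_2$.

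The second assertion appears as Lemma 12.5.5 of [Ho1], but Pillay [P2] explains that it had never been proved.

An *$n$-flag* is a structure $(W;B_1,\dots,B_n)$ in which $W\models T$ and each $B_i$ is the universe of an elementary substructure of $(W;B_1,\dots,B_{i-1})$. It is *atomic* if $W$ is atomic over $B_1\cup\dots\cup B_n\cup P(W)$. Let $(\mathrm A_n)$ be the statement that every $n$-flag is atomic.

**Theorem B.** The following are equivalent.

1. $T$ is relatively categorical.
2. $T$ is relatively $\aleph_n$-categorical for every $n<\omega$.
3. $(\mathrm A_n)$ holds for every $n<\omega$.
4. Every $M\models T$ is constructible over $P(M)$.

Condition 3 need only be checked on countable flags, so it is a $\Pi^1_1$ property of $T$. Relative categoricity is therefore absolute. By the examples of Hart and Shelah [HS], no finite set of the $\aleph_n$ suffices in condition 2.

### Method

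The starting point is the idea of Baldwin and Shelah's primal framework [BS]. They replace "generated by" with "prime over", and build prime models over an independent diagram one node at a time. Base extension and transitivity make the order of construction irrelevant. Sections 2 and 3 develop such a calculus over $P$, with flags as the independent diagrams. The induction that trades cardinality for dimension is Shelah's [Sh1, Sh2].

In [BS], prime models over the basic diagrams exist by axiom. Our main task is to derive their existence from categoricity. We take a least $n$ for which $(\mathrm A_n)$ fails and proceed in three stages.

1. A construction of size $\aleph_n$ shows that the relevant types over the boundary of a certain countable flag fall into countably many orbits (Section 5). No diamond principle is needed.
2. This yields an amalgamation property in one more dimension (Section 6).
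3. That amalgamation property, a commutator identity and a minimal-rank argument give a contradiction (Section 7).

We work in a sufficiently saturated and strongly homogeneous $\mathfrak C\models T$, and write $P$ for $P(\mathfrak C)$. Models of $T$ are small elementary substructures of $\mathfrak C$. Tuples are finite.

## 2. Flags and constructibility

For a flag $F=(W;B_1,\dots,B_n)$, call $W=\operatorname{top}F$ its *top* and the $B_i$ its *faces*. Put
$$\partial F=B_1\cup\dots\cup B_n,\qquad P(F)=P(W).$$
For $u\subseteq\{1,\dots,n\}$, let $B_u=\bigcap_{i\in u}B_i$, with $B_\emptyset=W$, and let
$$F_u=(B_u;(B_{u\cup\{i\}})_{i\notin u}).$$
The notation $F\prec G$ refers to the language with predicates for the faces.

**Lemma 2.1.**

(a) Deleting a face from a flag leaves a flag. Each $F_u$ is a flag.

(b) Let $F\prec G$. A formula isolating a complete type over $\partial F\cup P(F)$ also isolates a complete type over $\partial G\cup P$.

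*Proof.* (a) The first assertion is clear. For the second it suffices to treat $u=\{j\}$. The requirement on a face $i<j$ follows from $B_j\prec(W;B_1,\dots,B_{j-1})$. For $i>j$, relativize $B_i\prec(W;B_1,\dots,B_{i-1})$ to $B_j$.

(b) Let $\theta(x)$ be the formula. For each $\varphi$, the flag $F$ satisfies "$\theta(x)$ decides $\varphi(x,y,z)$ for all $y$ in the boundary and all $z$ in $P$". Hence $G$ does too. For fixed $y\in\partial G$ this is an $\mathcal L$-statement, so it holds in $\mathfrak C$. ∎

By (b) and the Löwenheim–Skolem theorem, $(\mathrm A_n)$ follows from its restriction to countable flags.

A model is *constructible* over $A$ if it has an enumeration $(a_\xi)$ with each $\operatorname{tp}(a_\xi/A\cup\{a_\eta:\eta<\xi\})$ isolated. A constructible model is prime over $A$. By Ressayre's theorem, any two constructible models over $A$ are isomorphic over $A$ (see [TZ]).

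**Proposition 2.2.** If $(\mathrm A_n)$ holds for all $n$, then the top of every flag $F$ is constructible over $\partial F\cup P(F)$.

*Proof.* We use induction on the size of the top $W$, for all numbers of faces at once. Countable atomic models are constructible.

If $W$ is uncountable, write $F$ as the union of a continuous elementary chain of smaller flags $F^\alpha$ with tops $W^\alpha$. Appending $W^\alpha$ as a last face of $F^{\alpha+1}$ gives a flag. By induction, $W^{\alpha+1}$ is constructible over
$$\partial F^{\alpha+1}\cup W^\alpha\cup P(F^{\alpha+1}).$$
Likewise $W^0$ is constructible over $\partial F^0\cup P(F^0)$.

Each $F^\beta$ is atomic. By Lemma 2.1(b), the type of $W^\beta$ over $\partial F^\beta\cup P(F^\beta)$ implies its type over $\partial F\cup P$. So if $\partial F^\beta\cup P(F^\beta)\subseteq D\subseteq W^\beta$ and $a\in W^\beta$, then
$$\operatorname{tp}(a/D)\vdash\operatorname{tp}(a/D\cup\partial F\cup P).$$
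The constructions therefore concatenate to a construction of $W$ over $\partial F\cup P(F)$. ∎

The rest of the paper proves the following.

**Theorem 2.3.** If $T$ is relatively $\aleph_m$-categorical for all $m\le n$, then $(\mathrm A_n)$ holds.

*Proof of Theorems A and B from Theorem 2.3.* In Theorem B, $1\Rightarrow2$ is trivial and $2\Rightarrow3$ is Theorem 2.3. The implication $3\Rightarrow4$ is Proposition 2.2 for $0$-flags, and $4\Rightarrow1$ is Ressayre's theorem.

Now suppose $T$ is relatively categorical. By quantifier elimination, an elementary embedding $P(M_1)\to P(M_2)$ is a partial elementary map from $M_1$ to $M_2$. It extends to $M_1$ because $M_1$ is prime over $P(M_1)$.

Existence follows by Pillay's argument [P2, §2], by induction on the size of $N\models T^P$. For countable $N$ it follows from the omitting types theorem [P2, Lemma 1.7]. Otherwise write $N$ as the union of a continuous elementary chain of smaller models $N_\alpha$. Build an elementary chain with $P(M_\alpha)=N_\alpha$. At successors, take any model over $N_{\alpha+1}$ and embed $M_\alpha$ into it over $N_\alpha$. At limits, take unions. ∎

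## 3. Prime models below dimension $n$

### Standard facts

A *trace* of a tuple $a$ is a set $\varphi(a,P)=\{c\in P^{|z|}:\ \models\varphi(a,c)\}$, where $\varphi(x,z)$ is an $\mathcal L$-formula.

A definable set $D$ is *$0$-co-analyzable* if it is finite. It is *$(r+1)$-co-analyzable* if some definable $\rho\subseteq D\times P^\ell$ projects onto $D$ and has all its fibres $\{x:\rho(x,c)\}$ $r$-co-analyzable. Arbitrary parameters are allowed.

Relative $\aleph_0$-categoricity has the following known consequences. See [P1], [HHM, Proposition 2.4] and [P2, 1.9, 1.10, 1.15, 1.21].

**(F1)** $(\mathrm A_0)$ holds. For each $\varphi$ there is a formula $\chi_\varphi$ such that, for every model $M$ and $a\in M$, we have $\varphi(a,P)=\chi_\varphi(P,d)$ for some $d\in P(M)$.

**(F2)** If $M\prec M'$ and $P(M)=P(M')$, then $M=M'$. In particular $|M|=|P(M)|$.

**(F3)** $\mathfrak C$ is $r$-co-analyzable for some $r$.

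It follows that each $\mathfrak C^m$ is co-analyzable in finitely many steps. Indeed, analyze the first coordinate down to finite sets, separate their points using elements of $P$, and proceed to the next coordinate.

For $N\prec P$, call a set $A$ *based on $N$* if all traces of tuples from $A$ are $N$-definable. A model $M$ is based on $P(M)$. Call a map $f$ *$P$-elementary* if $f\cup\mathrm{id}_P$ is an elementary map. Such maps preserve traces. We use three observations freely.

- If $A$ is based on $N$, then $\operatorname{tp}(A/N)\vdash\operatorname{tp}(A/P)$. So an elementary map on $A\cup N$ that fixes $N$ pointwise is $P$-elementary. Every small set is based on a small $N$. Hence a $P$-elementary map on a small set extends to a $P$-elementary map on any larger small set.
- If $A$ is based on $N$ and both are countable, then some countable model $M\supseteq A$ has $P(M)=N$. Indeed, every nonempty subset of $P$ definable over $A\cup N$ meets $N$, so the omitting types theorem applies.
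- In that situation, the types $\operatorname{tp}(a/A\cup N)$ with $A\cup a$ based on $N$ form a dense $G_\delta$ subset of $S_x(A\cup N)$. Density follows from the preceding observation. For fixed $\varphi$ and $b\in A$, it is an open condition that $\varphi(x,b,P)$ be $N$-definable.

**From now on**, $n\ge1$, the theory $T$ is relatively $\aleph_m$-categorical for all $m\le n$, and $(\mathrm A_k)$ holds for all $k<n$. By induction, it suffices to prove $(\mathrm A_n)$.

### Gluing and extension

**Lemma 3.1 (gluing).** Let $F$ be a $k$-flag with $k\le n$. A map on $\partial F$ that is $P$-elementary on each face is $P$-elementary.

*Proof.* Use induction on $k$. The map $f$ is $P$-elementary on $A=B_1\cup\dots\cup B_{k-1}$. After composing with an extension of $(f|_A)^{-1}$, we may assume that $f$ fixes $A$ pointwise.

The $(k-1)$-flag $F_{\{k\}}$ is atomic and is elementary in $(W;B_1,\dots,B_{k-1})$. By Lemma 2.1(b),
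$$\operatorname{tp}(B_k/(A\cap B_k)\cup P)\vdash\operatorname{tp}(B_k/A\cup P).$$
This gives the result. ∎

**Lemma 3.2 (primeness).** Let $F$ be a countable $k$-flag with top $W$, where $k<n$. Let $Y\subseteq W$ be finite, and let $f$ be $P$-elementary on $\partial F\cup Y$. If a model $M$ contains $P(F)$ and the image of $f$, then $f$ extends to a $P$-elementary map $W\to M$. This map is onto if $P(M)=P(F)$.

*Proof.* The model $W$ is countable and atomic, hence prime, over $\partial F\cup Y\cup P(F)$. Surjectivity follows from (F2). ∎

A *lift* of a $k$-flag $F$ is a family of models $(B'_u)$, indexed by the nonempty $u\subseteq\{1,\dots,k\}$, such that $P(B'_u)=P(B_u)$ and $B'_u\subseteq B'_v$ whenever $u\supseteq v$. A *completion* of the lift is a model that contains every $B'_u$ and has $P$-part $P(F)$.

**Lemma 3.3.** Let $(B'_u)$ be a lift of a $k$-flag $F$, where $k\le n$.

(a) If $F$ is countable, there is a $P$-elementary map $f$ on $\partial F$ with $f(B_u)=B'_u$ for all $u\neq\emptyset$.

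(b) If $F$ has size at most $\aleph_{n-k}$, the lift has a completion.

*Proof.* (a) Define $f$ on $B_u$ by downward induction on $|u|$. The map already defined on $\partial F_u$ is $P$-elementary by Lemma 3.1. It extends onto $B'_u$ by Lemma 3.2.

(b) Use induction on the size $\aleph_m$ of the top $W$, for all $k$ at once. If $m=0$, extend the map in (a) to $W$ and take the image.

For $m>0$, take a continuous increasing chain $(K_\alpha)_{\alpha<\omega_m}$ of elementary submodels of a large $H(\lambda)$, each of size $\aleph_{m-1}$. Require that $K_\alpha\in K_{\alpha+1}$, that all the data belong to $K_0$, and that $\omega_m\subseteq\bigcup_\alpha K_\alpha$.

We build a continuous increasing chain in which $M'_\alpha$ completes the lift $(B'_u\cap K_\alpha)$ of $F\cap K_\alpha$. The model $M'_0$ exists by induction. Given $M'_\alpha$, consider the $(k+1)$-flag
$$(W\cap K_{\alpha+1};\ B_1\cap K_{\alpha+1},\dots,B_k\cap K_{\alpha+1},\ W\cap K_\alpha).\tag{3.1}$$
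It has the following lift: put $M'_\alpha$ at $\{k+1\}$, and for nonempty $u\subseteq\{1,\dots,k\}$ put $B'_u\cap K_{\alpha+1}$ at $u$ and $B'_u\cap K_\alpha$ at $u\cup\{k+1\}$.

By induction this lift has a completion. *Any* completion can serve as $M'_{\alpha+1}$. The union of the chain completes $(B'_u)$. ∎

A map between boundaries is *face-preserving* if it sends the $i$-th face into the $i$-th face for every $i$. Let $\Gamma(G)$ be the set of face-preserving $P$-elementary maps $\partial G\to\partial G$. By (F2), these maps send each face onto itself, so $\Gamma(G)$ is a group.

In the next two lemmas, $F=(W;B_1,\dots,B_n)$ and $G=(V;C_1,\dots,C_n)$ are countable $n$-flags.

**Lemma 3.4.** Suppose $F\prec G$, and let $h:\partial F\to\partial G$ be face-preserving and $P$-elementary. On any finite $Y\subseteq\partial F$, the map $h$ agrees with some $\delta\in\Gamma(G)$.

*Proof.* Enlarge $Y$, keeping it finite, so that for each $u\neq\emptyset$ the type of $Y\cap B_u$ over $\partial F_u\cup P(F_u)$ is isolated by a formula over $(Y\cap\partial F_u)\cup P(F_u)$. To do this, add the required parameters in order of increasing $|u|$. A parameter added for $u$ lies in $\partial F_u$. If it also lies in $B_v$ with $|v|\le|u|$, then it lies in $\partial F_v$. So the earlier requirements are preserved.

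Define $\delta$ on $C_u$ by downward induction on $|u|$, in agreement with $h|_Y$. By Lemma 3.1, $\delta$ is $P$-elementary on $\partial G_u$. By Lemma 2.1(b), the chosen formula isolates the type of $Y\cap B_u$ over $\partial G_u\cup P$. Since $\delta$ and $h$ agree on its parameters, $\delta|_{\partial G_u}\cup h|_{Y\cap B_u}$ is $P$-elementary. Extend it to a map $C_u\to C_u$ by Lemma 3.2. ∎

Call $F\subseteq G$ a *step* if $W\subseteq V$, $B_i=W\cap C_i$ for all $i$, and there is $j$ such that:

- $C_j=B_j$;
- replacing the face $C_j$ of $G$ by $W$ gives a flag $G^*$.

The next lemma plays the role of base extension.

**Lemma 3.5.** Suppose $G$ is obtained from $F$ by finitely many steps.

(a) If $a\cup\partial F$ is based on $P(F)$, then
$$\operatorname{tp}(a/\partial F\cup P(F))\vdash\operatorname{tp}(a/\partial G\cup P).$$
Moreover, if $A\subseteq\partial G$ and $M$ is a model containing $W\cup A$, then $a\cup A$ is based on $P(M)$.

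(b) Every face-preserving $P$-elementary map $h:\partial F\to\partial G$ extends to an element of $\Gamma(G)$.

*Proof.* (a) The second assertion follows from the first. Indeed, for $b\in A$, the value of $\varphi(a,b,P)$ is then determined by one formula in $\operatorname{tp}(a/\partial F\cup P(F))$. That formula has a solution $a'\in W$, so this set is a trace of $a'b\in M$.

It therefore suffices to prove the first assertion for one step. Let $A_0=\bigcup_{i\neq j}C_i$. Take a model $W'\supseteq\partial F\cup a$ with $P(W')=P(F)$. Apply Lemma 3.2 to $F$ with its $j$-th face deleted. It gives a $P$-elementary bijection $f:W\to W'$ fixing $W\cap A_0$ pointwise.

Let $g$ be any $P$-elementary map on $W'$ fixing $\partial F$ pointwise. By gluing in $G^*$, both $f\cup\mathrm{id}_{A_0}$ and $gf\cup\mathrm{id}_{A_0}$ are $P$-elementary. Hence so is $g\cup\mathrm{id}_{A_0}$. This map also fixes $C_j=B_j$, so it fixes $\partial G$. Every realization of $\operatorname{tp}(a/\partial F\cup P(F))$ has the form $g(a)$ for such a $g$, and the assertion follows.

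(b) We extend $h$ through the steps in turn, always as a face-preserving map into the boundary of the final flag. For one step, in the notation of the definition, define $h$ on $C_u$ by downward induction on $|u|$.

If $j\in u$, then $C_u=B_u$ and there is nothing to do. If $j\notin u$, the part of $C_u$ on which $h$ is already defined is exactly $\partial G^*_u$. Lemmas 3.1 and 3.2 extend $h$ to $C_u$, with values in the corresponding intersection of faces of the final flag. The resulting map on the whole boundary is $P$-elementary by Lemma 3.1. ∎

## 4. A minimal counterexample and its template

Suppose for a contradiction that $(\mathrm A_n)$ fails.

For a countable $n$-flag $F$, an *$F$-type* is a type $\operatorname{tp}(a/\partial F\cup P(F))$ such that $a\cup\partial F$ is based on $P(F)$.

Let $F$ be countable and non-atomic. If isolated types were dense over $\partial F\cup P(F)$ in every arity, there would be a countable atomic model over this set. It would embed into $\operatorname{top}F$, and the embedding would be onto by (F2). So some nonempty clopen set of types has no isolated points. By Baire's theorem, it contains uncountably many $F$-types.

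By (F3), we may therefore make the following choice.

> Let $r$ be least such that, for some countable $n$-flag $F$, some $r$-co-analyzable definable set $D$ contains realizations of uncountably many $F$-types.

Fix such $F=(W;B_1,\dots,B_n)$ and $D$. Clearly $r\ge1$. Fix $\rho\subseteq D\times P^\ell$ witnessing that $D$ is $r$-co-analyzable, and a tuple $e$ over which $D$ and $\rho$ are defined.

The $F$-types realized in $D$ form an uncountable $G_\delta$ set, which contains a Cantor set $\Sigma$. Choose a countable $\Omega\subseteq D$ whose types form a dense subset of $\Sigma$. Choose a countable model $W_{n+1}$ containing $W$, $e$ and the tuples in $\Omega$. Put
$$\mathfrak A=(W_{n+1};W,B_1,\dots,B_n,\Omega).$$

### Iterated ultrapowers

For $0\le k\le n$, let $W_k=B_{\{k+1,\dots,n\}}$. Regard it as a $k$-flag with faces $B_i\cap W_k$ for $i\le k$. Fix a nonprincipal ultrafilter $U$ on $\omega$.

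Ultrapowers by $U$ are $\aleph_1$-saturated. So for $1\le k\le n$ there is an embedding $W_k\to W_{k-1}^\omega/U$ over $W_{k-1}$ that is elementary in the language with the first $k-1$ faces. There is also an $\mathcal L$-elementary embedding $W_{n+1}\to W_n^\omega/U$ over $W_n$. Represent these embeddings by functions $\iota_k:W_k\times\omega\to W_{k-1}$. Take a countable $\mathfrak K\prec H(\lambda)$ containing $\mathfrak A$, $U$ and the $\iota_k$.

For a linear order $Y$, let $\mathfrak A^Y$ be Gaifman's iterated ultrapower along $Y$ (see [CK, §6.5]), formed using only functions in $\mathfrak K$. Its elements are classes $[f,\bar y]$, where $\bar y$ is an increasing $m$-tuple from $Y$ and $f:\omega^m\to\mathfrak A$ belongs to $\mathfrak K$. Relations and equality are evaluated on a common tuple $y_1<\dots<y_m$ by the quantifier $\forall^Ul_1\cdots\forall^Ul_m$. Here $\forall^U$ means "for $U$-almost all".

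Łoś's theorem holds, and order embeddings induce elementary embeddings. If $Y$ is countable, so is $\mathfrak A^Y$. For suborders $Y,Y'$ of one order,
$$\mathfrak A^Y\cap\mathfrak A^{Y'}=\mathfrak A^{Y\cap Y'}.\tag{4.1}$$
To see this, suppose $a=[f,\bar uy\bar v]$ lies in $\mathfrak A^{Y'}$ and $y\notin Y'$. Replacing $y$ by a new point immediately before it does not change $a$. Thus
$$\forall^U\bar\imath\,\forall^Ul'\,\forall^Ul\,\forall^U\bar\jmath\quad f(\bar\imath,l',\bar\jmath)=f(\bar\imath,l,\bar\jmath).$$
Choosing $l'$ as a function of $\bar\imath$ eliminates $y$ from the representation. Repeating this proves (4.1).

For a linear order $Z$, let $\widehat Z$ be the set of nonempty finite sequences from $Z$. Order it so that longer sequences come first and sequences of equal length are compared lexicographically. Thus $Z$ is a final segment of $\widehat Z$. The longer sequences will be needed in Lemma 4.4.

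Let $M_k(Z)=W_k^{\widehat Z}$ be the interpretation of $W_k$ in $\mathfrak A^{\widehat Z}$. For $k\le n$ this is a $k$-flag, whose last face is $M_{k-1}(Z)$ if $k\ge1$. Write $M(Z)=M_0(Z)$.

Apply $\iota_k$ to representing functions, attaching its second argument to a new last point. This gives embeddings
$$M_k(Z)\longrightarrow M_{k-1}(Z+1)\qquad(1\le k\le n+1).\tag{4.2}$$
They are natural in $Z$, and they restrict to the inclusion on $M_{k-1}(Z)$. They are $\mathcal L$-elementary, and for $k\le n$ they are elementary with the first $k-1$ faces included.

A *DLO* is a dense linear order without endpoints. A functor $\Phi$ on linear orders is *finitary* if every element of $\Phi(Z)$ comes from $\Phi(s)$ for some finite $s\subseteq Z$.

**Lemma 4.1.** Let $\Phi$ be a finitary functor from linear orders and embeddings to relational structures and homomorphisms. If $Z\subseteq Z'$ are countable DLOs, then $\Phi(Z)\to\Phi(Z')$ is an elementary embedding.

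*Proof.* On any finite subset of $Z$, the inclusion agrees with an isomorphism $Z\to Z'$. So on any finite tuple, the induced map agrees with an isomorphism $\Phi(Z)\to\Phi(Z')$. ∎

### Three standard flags

Fix countable DLOs $X$, $Q=Q^{\rm lo}+Q^{\rm hi}$ and $E=Q'+Q+Q''$, where all summands are DLOs. Write $Z_\infty$ for $Z$ with a last point $\infty$ added. Define
$$R^-Z=Z+Q^{\rm lo},\qquad R^0Z=Z+Q,\qquad R^+Z=(Z_\infty\times E_\infty)\setminus\{(\infty,\infty)\},$$
where the product is ordered lexicographically. There are natural inclusions
$$Z\subseteq R^-Z\subseteq R^0Z\subseteq R^+Z.$$
The last is given by $z\mapsto(z,\infty)$ and $q\mapsto(\infty,q)$.

For $0\le k\le n$ and $R_{k+1},\dots,R_n\in\{R^-,R^0,R^+\}$, define $\mathbf F(k;R_{k+1},\dots,R_n)$ as follows. Its top and first $k$ faces are those of $M_k(R_{k+1}\cdots R_nX)$. For $i>k$, its $i$-th face is given by the same expression with $R_i$ omitted.

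Fix $q_0\in Q^{\rm lo}$. Sending the new point in (4.2) to $q_0$ embeds $M_k(Z)$ into $M_{k-1}(R^-Z)$.

**Lemma 4.2.** Each $\mathbf F(k;R_{k+1},\dots,R_n)$ is a countable $n$-flag. The following are steps:

(a) replacing one $R_j$ by a larger one;

(b) for $k\ge1$, the embedding $\mathbf F(k;R_{k+1},\dots,R_n)\subseteq\mathbf F(k-1;R^-,R_{k+1},\dots,R_n)$.

*Proof.* The flag conditions for $i\le k$ hold by Łoś's theorem.

For $i>k$, put $Z_i=R_{i+1}\cdots R_nX$. Let $\Phi_i(Z)$ be the $k$-flag $M_k(R_{k+1}\cdots R_{i-1}Z)$, expanded by the predicates obtained by omitting one of $R_{k+1},\dots,R_{i-1}$. The top with its first $i-1$ faces is $\Phi_i(R_iZ_i)$, and the $i$-th face is $\Phi_i(Z_i)$. Lemma 4.1 gives the flag condition.

In (b), put $j=k$. In both cases the $j$-th face is unchanged. The old top, with its first $j-1$ faces, is elementary in the new top with its first $j-1$ faces. This follows from Lemma 4.1 for $\Phi_j$ in case (a), and from (4.2) in case (b).

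For $i>j$, expand the functor $\Phi_i$ of the new flag by a predicate for the top of the functor $\Phi_i$ of the old flag. Naturality makes this a functor. Lemma 4.1 now shows that the new $i$-th face is elementary with this predicate included, and that it meets the old top in the old $i$-th face. ∎

Let $L^-$, $L$ and $L^+$ be the flags $\mathbf F(0;R,\dots,R)$ for $R=R^-$, $R^0$ and $R^+$ respectively. Then
$$M_n(X)\subseteq L^-\subseteq L\subseteq L^+,$$
and each inclusion is a finite chain of steps.

Two applications of (4.2) give $M_{n+1}(X)\to M_n(X+1)\to M_{n-1}(X+2)$. Send the last new point to $q_0$ and the other to a smaller point of $Q^{\rm lo}$. By naturality, this extends our embedding of $M_n(X)$ to an elementary embedding of $M_{n+1}(X)$ into $\operatorname{top}L^-$. We place $\operatorname{top}L^+$ in $\mathfrak C$ so that this embedding is the identity on $W_{n+1}$. In particular, $e\in\operatorname{top}L^-$.

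We need explicit descriptions of $L$ and $L^+$. The top of $L$ is $M(\Lambda)$, where
$$\Lambda=X+Q_n+\dots+Q_1$$
and each $Q_i$ is a copy of $Q$. The $i$-th face of $L$ omits $Q_i$.

The top of $L^+$ is $M(J)$, where $J$ is the lexicographically ordered set of all
$$(x,y_n,\dots,y_1)\in X_\infty\times E_\infty^n$$
other than $(\infty,\dots,\infty)$. The $i$-th face of $L^+$ is $M(J_i)$, where $J_i$ is defined by $y_i=\infty$. A point of $X$, or of $Q_i$, is identified with the tuple having that point in the corresponding coordinate and $\infty$ elsewhere.

**Lemma 4.3.** The set $D$ contains realizations of uncountably many $L^-$-types.

*Proof.* By Lemma 3.5(a), it suffices to prove this for $M_n(X)$-types. Let $A=\partial F$ and $N=P(F)$. Use a star for interpretations in $\mathfrak A^{\widehat X}$, so that $A^*$ and $N^*$ are the boundary and $P$-part of $M_n(X)$.

For $a\in\Omega$ and $b\in A$, every trace $\varphi(a,b,P)$ equals $\chi_\varphi(P,d)$ for some $d\in N$. This statement transfers to the starred sets. So the elements of $\Omega^*\subseteq D$ realize $M_n(X)$-types.

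Let $\Sigma^*\subseteq S_x(A^*\cup N^*)$ be the closure of the set of these types. Every member of $\Sigma^*$ is realized in $D$. The $M_n(X)$-types form a dense $G_\delta$ subset of $\Sigma^*$. Suppose this subset is countable. Then the isolated points of $\Sigma^*$ are dense, by Baire's theorem.

Call a formula $\theta$ over $A\cup N$ *$\varphi$-constant* if it has a solution in $\Omega$ and, for each $b\in A$, the trace $\varphi(a,b,P)$ is the same for all its solutions $a\in\Omega$.

Let $\theta_0$ be a formula over $A\cup N$ with a solution in $\Omega$. Some formula over $A^*\cup N^*$ implies $\theta_0$ and isolates a point of $\Sigma^*$. That formula is $\varphi$-constant in the starred sense for every $\varphi$. By elementarity, for each $\varphi$ some $\varphi$-constant formula over $A\cup N$ implies $\theta_0$.

Thus, for each $\varphi$, the types containing a $\varphi$-constant formula form a dense open subset of $\Sigma$. Uncountably many $p\in\Sigma$ belong to all these sets. By compactness, each such $p$ extends to some $p^*\in\Sigma^*$.

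Let $\theta\in p$ be $\varphi$-constant, and let $b\in A^*$. On the solutions of $\theta$ in $\Omega^*$, the trace $\varphi(x,b,P)$ has a single value $\chi_\varphi(P,d)$ with $d\in N^*$. Hence $p^*$ contains the formula expressing $\varphi(x,b,P)=\chi_\varphi(P,d)$. So all these $p^*$ are $M_n(X)$-types, contradicting countability. ∎

For finite $s\subseteq\widehat J$, put
$$V_s=W_0^{\,\widehat{J_1}\cup\dots\cup\widehat{J_n}\cup s}.$$
There are countably many such models. Each contains $\partial L^+$, and every tuple from $\operatorname{top}L^+$ lies in one of them.

**Lemma 4.4.** Let $\Delta\subseteq P^m$ be definable over $\operatorname{top}L$, and let $\chi$ be an $\mathcal L$-formula. Suppose $\chi(P,d)$ takes infinitely many values as $d$ ranges over $\Delta$. Then for every $s$ there is a tuple $d\in\Delta$ from $P(L)$ such that $\chi(P,d)$ is not definable over $V_s$.

*Proof.* Represent the parameters of $\Delta$ on a tuple $\bar z$ from $\widehat\Lambda$. Let $\Delta(\bar m)$ be the corresponding definable sets in $W_0$.

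Choose $y\in\widehat\Lambda$ that is longer than every sequence in $\bar z\cup s$ and has an entry from every $Q_i$. Then $y<\bar z$, and $y$ belongs neither to $s$ nor to any $\widehat{J_i}$.

Choose $f\in\mathfrak K$ such that $f(0,\bar m),f(1,\bar m),\dots$ lists elements of $\Delta(\bar m)$ with pairwise different sets $\chi(P,\cdot)$, for as long as this is possible. For each fixed $l$, it is possible up to $l$ for almost all $\bar m$. So $d=[f,y\bar z]$ belongs to $\Delta$ and is a tuple from $P(L)$.

Add a new point $y'$ immediately after $y$, and put $d'=[f,y'\bar z]$. By the choice of $f$, the tuples $d$ and $d'$ define different subsets of $P$ by means of $\chi$. But they have the same type over $V_s$. Hence $\chi(P,d)$ is not definable over $V_s$. ∎

## 5. The use of categoricity

Write $\Gamma=\Gamma(L^+)$.

**Proposition 5.1.** Suppose $a\cup\partial L$ is based on $P(L)$. Then there is a $P$-elementary map $g$ on $\partial L^+\cup a$ with $g|_{\partial L^+}\in\Gamma$ and $g(a)\in\operatorname{top}L^+$.

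*Proof.* It suffices to find a map as follows:

> $(*)$ a $P$-elementary map $h:\partial L\cup a\to\operatorname{top}L^+$ that sends each face of $L$ into the corresponding face of $L^+$.

Indeed, $h|_{\partial L}$ then extends to some $\gamma\in\Gamma$ by Lemma 3.5(b), and $\gamma\cup h$ is $P$-elementary by Lemma 3.5(a).

Assume there is no map as in $(*)$. We construct two models with the same $P$-part that are not isomorphic over it.

**Frames.** Let
$$I=\bigl(\omega_n\times([0,1)\cap\mathbb Q)\bigr)\setminus\{(0,0)\},$$
ordered lexicographically. Call a subset of $I$ *full* if it is $I\cap(S\times[0,1))$ for some $S\subseteq\omega_n$ containing $0$. A full set is a DLO.

Given full sets $I=X_0\supseteq X_1\supseteq\dots\supseteq X_k$, define
$$\pi_i(y)=\min\{x\in X_i\cup\{\infty\}:x\ge y\},\qquad \Theta_i=\{y\in I:\pi_{i-1}(y)=\pi_i(y)\}.$$
Fullness guarantees that the minimum exists.

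For $0\le k\le n$, a *$k$-frame* consists of such a chain, ordinals $d_1,\dots,d_k$, and sets $Y,Y_1,\dots,Y_k\subseteq I$. With $Q_i^*=\{d_i\}\times((0,1)\cap\mathbb Q)$, we require:

1. $Q_i^*\subseteq X_{i-1}$, and $Q_i^*$ lies above $X_i$;
2. $X_k\cup\bigcup_jQ_j^*\subseteq Y$, and $X_k\cup\bigcup_{j\ne i}Q_j^*\subseteq Y_i\subseteq Y\cap\Theta_i$;
3. $|Y|=\aleph_{n-k}$, and $X_k$ has cofinality $\omega_{n-k}$;
4. $G=(M(Y);M(Y_1),\dots,M(Y_k))$ is a flag.

**Claim.** For every $k$-frame and every lift $(B'_u)$ of its flag $G$, there is a completion $M'$ admitting no $P$-elementary map $H:M'\to M(I)$ with $H(B'_{\{i\}})\subseteq M(\Theta_i)$ for all $i\le k$.

We prove the claim by downward induction on $k$.

**The case $k=n$.** Choose isomorphisms $X_n\cong X$ and $Q_i^*\cong Q_i$. By condition 1, they combine to an order isomorphism from $\Lambda^*=X_n\cup\bigcup_iQ_i^*$ onto $\Lambda$.

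For every countable $Y'$ with $\Lambda^*\subseteq Y'\subseteq I$, this isomorphism extends to an order embedding
$$Y'\to J\quad\text{that maps }Y'\cap\Theta_i\text{ into }J_i\text{ for each }i.\tag{5.1}$$
To construct it, first send $y$ to $(\pi_n(y),y_n,\dots,y_1)$, where
$$y_i=\begin{cases}\infty&\text{if }y\in\Theta_i,\\ \pi_{i-1}(y)&\text{otherwise.}\end{cases}$$
This tuple is never $(\infty,\dots,\infty)$, since $\pi_0(y)=y$.

The map is increasing. Indeed, let $y<y'$, and let $i$ be greatest with $\pi_i(y)\neq\pi_i(y')$. If $i=n$, the first coordinates decide the comparison. Otherwise the coordinates preceding $y_{i+1}$ agree, and
$$y_{i+1}=\pi_i(y)<\pi_i(y')\le y'_{i+1}.$$

A point of $X_n$, or of $Q_i^*$, goes to the tuple with that point in the corresponding coordinate and $\infty$ elsewhere. Only countably many points of $I$ occur as values of $y_i$, and $Q_i^*$ is convex among them. So we can embed them into $E$, extending $Q_i^*\cong Q$. This gives (5.1).

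Apply (5.1) to $Y$, and extend the induced embedding $M(Y)\to M(J)$ to an automorphism $\sigma$ of $\mathfrak C$. Then $\sigma(\partial G)\subseteq\partial L^+$ and $\operatorname{top}L\subseteq\sigma(M(Y))$. By Lemma 3.5(a), the set $\sigma^{-1}(a)\cup\partial G$ is based on $P(G)$. It therefore lies in a model with $P$-part $P(G)$.

Extend the map of Lemma 3.3(a) to a $P$-elementary map $f$ on that model. Its image $M'$ completes the lift.

Suppose $H$ were as in the claim. By condition 2, the map $Hf\sigma^{-1}$ sends the $i$-th face of $L$ into $M(\Theta_i)$. Choose a countable $Y'\supseteq\Lambda^*$ such that it sends $\partial L\cup a$ into $M(Y')$ and the $i$-th face into $M(Y'\cap\Theta_i)$.

Compose with the embedding $M(Y')\to M(J)$ given by (5.1). The result is elementary on $\partial L\cup a\cup P(L)$. It fixes $P(L)$ pointwise, because $H$ and $f$ are $P$-elementary and both instances of (5.1) agree on $\Lambda^*$. It is therefore a map as in $(*)$, a contradiction.

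**From $k+1$ to $k$.** Run the construction in Lemma 3.3(b) with $m=n-k$, putting the whole frame and the functor's data in $K_0$.

At each $\alpha$ of cofinality $\omega_{n-k-1}$, the flag (3.1) is the flag of a $(k+1)$-frame. Its sets are
$$X_{k+1}=X_k\cap K_\alpha,\qquad Y\cap K_{\alpha+1},\qquad Y_i\cap K_{\alpha+1}\ \ (i\le k),\qquad Y_{k+1}=Y\cap K_\alpha.$$
We check the conditions that are not immediate.

Each $X_k\cap K_\beta$ is full and is bounded in $X_k$, with a strict upper bound in $X_k\cap K_{\beta+1}$. So $X_{k+1}$ has cofinality $\operatorname{cf}\alpha$, and we can choose $d_{k+1}\in K_{\alpha+1}$ satisfying condition 1. If $y\in I\cap K_\alpha$, then $\pi_k(y)\in X_{k+1}\cup\{\infty\}$ by elementarity. Thus $Y_{k+1}\subseteq\Theta_{k+1}$.

At each such $\alpha$, choose $M'_{\alpha+1}$ by the claim for $k+1$. Let $M'=\bigcup_\alpha M'_\alpha$.

Suppose $H:M'\to M(I)$ were as in the claim. For each $b\in M'$, choose a finite $s_b\subseteq I$ with $H(b)\in M(s_b)$. For club many $\alpha$,
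$$\pi_k(s_b)\subseteq(X_k\cap K_\alpha)\cup\{\infty\}\quad\text{for all }b\in M'_\alpha.$$
Take such an $\alpha$ of cofinality $\omega_{n-k-1}$. For the frame at $\alpha$, the displayed condition says that $s_b\subseteq\Theta_{k+1}$. So $H(M'_\alpha)\subseteq M(\Theta_{k+1})$. The restriction of $H$ to $M'_{\alpha+1}$ now contradicts the choice of that model. This proves the claim.

Apply the claim to the $0$-frame with $Y=I$. It gives a model $M'$ with $P(M')=P(M(I))$ that is not isomorphic to $M(I)$ over this $P$-part. Since $|M(I)|\le\aleph_n$, this contradicts our categoricity hypothesis. ∎

## 6. Amalgamation in one more dimension

Let $c$ be a tuple from $\operatorname{top}L$. A consistent formula $\theta(x)$ over $\partial L\cup P(L)\cup c$ is *tight over $c$* if, for all $\varphi$ and all $b\in\partial L$, the trace $\varphi(c,x,b,P)$ takes only finitely many values on the solutions of $\theta$.

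**Lemma 6.1.** There are elements $c_0,c_1,\dots$ such that
$$\operatorname{top}L=\partial L\cup P(L)\cup\{c_j:j<\omega\}$$
and each $c_j$ satisfies a formula that is tight over $c_{<j}$.

*Proof.* We first show that every consistent formula $\theta_0(x)$ over $\partial L\cup P(L)\cup c$ is implied by a formula that is tight over $c$. Suppose $\theta_0$ is a counterexample.

For finite $s\subseteq\widehat J$, consider the types over $\partial L\cup P(L)\cup c$ that contain $\theta_0$ and some formula
$$\varphi(c,x,b,P)=\chi_\varphi(P,d),$$
where $b\in\partial L$, $d\in P(L)$, and $\chi_\varphi(P,d)$ is not $V_s$-definable. They form an open set $O_s$.

This set is dense among the types containing $\theta_0$. Indeed, a consistent $\theta$ implying $\theta_0$ is not tight. Choose $\varphi$ and $b$ witnessing this, and apply Lemma 4.4 to
$$\Delta=\{d\in P:\exists x\,(\theta(x)\wedge\varphi(c,x,b,P)=\chi_\varphi(P,d))\}.$$

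By Baire's theorem, there is $a$ whose type lies in every $O_s$ and such that $ca\cup\partial L$ is based on $P(L)$. By Proposition 5.1, a $P$-elementary map sends $ca\cup\partial L$ into some $V_s$. All traces of tuples from $ca\cup\partial L$ are then $V_s$-definable, contradicting membership in $O_s$.

Now choose $c_j\in\operatorname{top}L$ successively as solutions of tight formulas. Use bookkeeping to ensure that $\partial L\cup P(L)\cup\{c_j:j<\omega\}$ passes the Tarski–Vaught test. By (F2), this set is all of $\operatorname{top}L$. ∎

Let $L'$ be defined like $L$, with $X+Q$ in place of $X$. By Lemma 4.1, $L\prec L'$.

**Lemma 6.2.** Every face-preserving $P$-elementary map $h:\partial L\to\partial L'$ extends to a $P$-elementary map $g$ on $\operatorname{top}L$ such that $g(\operatorname{top}L)\cup\partial L'$ is based on $P(L')$.

*Proof.* As in Lemma 4.1, there are isomorphisms $\lambda_t:L\to L'$, for $t<\omega$, that eventually fix each element of $\operatorname{top}L$. By Lemma 3.4, there are $\delta_t\in\Gamma(L')$ that eventually agree with $h$ at each element of $\partial L$.

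Extend $(\delta_t\cup\mathrm{id}_{P(L')})\circ\lambda_t$ from $\partial L\cup P(L)$ to an automorphism $\mu_t$ of $\mathfrak C$. Then:

- $\mu_t(\partial L)=\partial L'$ and $\mu_t(P(L))=P(L')$;
- at each element of $\partial L\cup P(L)$, the maps $\mu_t$ eventually agree with $h\cup\mathrm{id}_{P(L)}$.

We claim that for each $j$, each $\varphi$ and each $b\in\partial L'$, the traces
$$\varphi(\mu_t(c_{<j}),b,P)\qquad(t<\omega)\tag{6.1}$$
take only finitely many values.

This is trivial for $j=0$. Assume it for $j$. Let $\theta(x,c_{<j},b_0,d_0)$ be a tight formula satisfied by $c_j$, with $b_0\in\partial L$ and $d_0\in P(L)$. For large $t$, its image under $\mu_t$ is
$$\theta_t(x)=\theta(x,\mu_t(c_{<j}),h(b_0),d_0).$$
Let $\mathcal V_t$ be the set of values of $\varphi(\mu_t(c_{<j}),x,b,P)$ on the solutions of $\theta_t$. It is finite, because $\theta$ is tight and $\mu_t^{-1}(b)\in\partial L$.

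The set $\mathcal V_t$ is determined by
$$\{d\in P:\exists x\,(\theta_t(x)\wedge\varphi(\mu_t(c_{<j}),x,b,P)=\chi_\varphi(P,d))\}.$$
This is the section at $d_0$ of a trace of $(\mu_t(c_{<j}),b,h(b_0))$, for a formula independent of $t$. By the induction hypothesis, only finitely many sets $\mathcal V_t$ occur. Their union is finite, and $\mu_t(c_j)$ satisfies $\theta_t$. The claim follows for $j+1$.

Every trace in (6.1) is $P(L')$-definable, since $\mu_t(\operatorname{top}L)$ is a model containing $\partial L'$ with $P$-part $P(L')$.

Let $g(\operatorname{top}L)$ realize the $U$-limit of the types of $\mu_t(\operatorname{top}L)$ over $\partial L'\cup P(L')$. Then $g$ is elementary and extends $h\cup\mathrm{id}_{P(L)}$, so it is $P$-elementary. Each sequence (6.1) is constant on a set in $U$, and its constant value is $\varphi(g(c_{<j}),b,P)$. Thus $g(\operatorname{top}L)\cup\partial L'$ is based on $P(L')$. ∎

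We now define $2^n$ translates of $e$. The tuple $e$ comes from a finite subset of $X+Q_n^{\rm lo}+\dots+Q_1^{\rm lo}$. Choose an automorphism of $E$ that preserves $Q$ and moves the finitely many relevant points of $Q^{\rm lo}$ into $Q^{\rm hi}$.

Let it act on the coordinate $y_i$ of $J$, and let $\tau_i$ be the induced automorphism of the flag $L^+$. The $\tau_i$ commute, and **$\tau_i$ fixes the $i$-th face of $L^+$ pointwise**. For $\varepsilon\subseteq\{1,\dots,n\}$, put
$$e_\varepsilon=\Bigl(\prod_{i\in\varepsilon}\tau_i\Bigr)(e).$$

**Lemma 6.3.** For every $L^-$-type $p$, there is a tuple $t_p=(a_p,(e^p_\varepsilon)_{\varepsilon\neq\emptyset})$ such that:

- $t_p\cup\partial L$ is based on $P(L)$;
- $a_p$ realizes $p$;
- each $e^p_\varepsilon$ has the same type as $e_\varepsilon$ over $\partial L^+\cup P$.

*Proof.* Let $L[k]=\mathbf F(0;R_1,\dots,R_n)$, with $R_i=R^0$ for $i\le k$ and $R_i=R^-$ for $i>k$. Thus $L[0]=L^-$ and $L[n]=L$.

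Fix $k\ge1$. The index order of $L[k]$ is $X$ followed by $n+1$ dense layers:
$$X+Q_n^{\rm lo}+\dots+Q_{k+1}^{\rm lo}+Q_k^{\rm lo}+Q_k^{\rm hi}+Q_{k-1}+\dots+Q_1.$$
Omit one layer at a time, from right to left. By the proof of Lemma 4.2, the resulting models are the faces of an $(n+1)$-flag $G$ with the same top as $L[k]$. Intersections of these faces are computed by (4.1).

Let $W^{\rm lo}$ be the face omitting $Q_k^{\rm hi}$. It is the top of $L[k-1]$, and it is not the last face of $G$. Let $A$ be the union of the other $n$ faces. Then:

- $A\cap W^{\rm lo}=\partial L[k-1]$;
- $A\supseteq\partial L[k]$;
- $A$ contains $e_\varepsilon$ whenever $\max\varepsilon=k$, because this tuple lies in the face omitting $Q_k^{\rm lo}$.

We show the following.

> $(**)$ If $t\cup\partial L[k-1]$ is based on $P(L[k-1])$, there is $t'$ with the same type as $t$ over $\partial L[k-1]\cup P$ such that $t'\cup A$ is based on $P(L[k])$.

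Let $G'$ be $G$ with its last face deleted, and let $G''=G_{\{n+1\}}$. The pair $G''\prec G'$ is isomorphic to $L\prec L'$, so Lemma 6.2 applies to it.

Take a model $W'\supseteq t\cup\partial L[k-1]$ with $P$-part $P(L[k-1])$. Replace the face $W^{\rm lo}$ of $G'$ by $W'$, keeping the other faces and all the original intersections of two or more faces. This gives a lift of $G'$. By Lemma 3.3(a), there is a $P$-elementary map $f$ from the union of this lift onto $\partial G'$ that takes each member of the lift to the corresponding original model.

The restriction $f|_{\partial G''}$ is face-preserving. By Lemma 6.2, it extends to a $P$-elementary map $g$ on the last face of $G$ whose image, together with $\partial G'$, is based on $P(L[k])$.

Define $g'$ on $A$ by using $g$ on the last face and $f$ on the others. These maps agree on the overlaps, which lie in $\partial G''$. The set $A$ is the boundary of an $n$-flag, so $g'$ is $P$-elementary by Lemma 3.1. Also $g'(A)\cup f(t)$ is based on $P(L[k])$, since $f(t)\in\partial G'$.

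Extend $(g')^{-1}$ to a $P$-elementary map defined on $f(t)$, and let $t'$ be the image of $f(t)$. The maps $g'$ and $f$ agree on $\partial L[k-1]$. This proves $(**)$.

Start with a realization of $p$. For $k=1,\dots,n$, apply $(**)$ to the current tuple and then append the tuples $e_\varepsilon$ with $\max\varepsilon=k$. Later stages preserve the type of such a tuple over $\partial L[k]\cup P$. By Lemma 3.5(a), they therefore preserve its type over $\partial L^+\cup P$. The final tuple is as required. ∎

## 7. The contradiction

For $\varepsilon\subseteq\{1,\dots,n\}$, define the subgroup
$$\Gamma_\varepsilon=\{\gamma\in\Gamma:\gamma\cup\mathrm{id}_{e_\varepsilon}\text{ is }P\text{-elementary}\}.$$

**Lemma 7.1.** $\displaystyle\bigcap_{\varepsilon\neq\emptyset}\Gamma_\varepsilon\subseteq\Gamma_\emptyset$.

*Proof.* Each $\tau_i$ extends to an automorphism of $\mathfrak C$, which preserves $P$ setwise. So conjugation by $\tau_i$ preserves $\Gamma$, and
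$$\tau_i^{-1}\Gamma_{\varepsilon\cup\{i\}}\tau_i=\Gamma_\varepsilon\qquad(i\notin\varepsilon).$$

Let $\gamma$ belong to the intersection. Put
$$\gamma_0=\gamma,\qquad\beta_i=\tau_i^{-1}\gamma_{i-1}^{-1}\tau_i,\qquad\gamma_i=\beta_i\gamma_{i-1}.$$
By induction on $i$, we have $\beta_i\in\Gamma_\varepsilon$ for every $\varepsilon\subseteq\{i+1,\dots,n\}$, and $\gamma_i\in\Gamma_\varepsilon$ for every nonempty such $\varepsilon$. In particular, every $\beta_i$ belongs to $\Gamma_\emptyset$.

Also $\gamma_i$ is the identity on the first $i$ faces. On the $i$-th face this holds because $\tau_i$ is the identity there. On the earlier faces it holds because $\gamma_{i-1}$ is the identity there.

Hence $1=\gamma_n=\beta_n\cdots\beta_1\gamma$, and so $\gamma\in\Gamma_\emptyset$. ∎

*Proof of Theorem 2.3.* By Lemma 4.3, uncountably many $L^-$-types $p$ are realized in $D$. For each, take $t_p$ from Lemma 6.3, and apply Proposition 5.1 to $t_p$ to obtain a map $g_p$.

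The top of $L^+$ is countable. So $g_p(t_p)$ is the same tuple for all $p$ in some uncountable set $\mathcal S$.

Fix $p_0\in\mathcal S$, a realization $a\in D$ of $p_0$, and $c\in P^\ell$ with $\rho(a,c)$. By Lemma 3.5(a), the tuples $a$ and $a_{p_0}$ have the same type over $\partial L^+\cup P$.

Let $p\in\mathcal S$. The $P$-elementary map $g_p^{-1}g_{p_0}$ sends $t_{p_0}$ to $t_p$ and restricts to some $\gamma\in\Gamma$. For $\varepsilon\ne\emptyset$, both $e_\varepsilon^{p_0}$ and $e_\varepsilon^p$ have the type of $e_\varepsilon$ over $\partial L^+\cup P$. Thus $\gamma\in\Gamma_\varepsilon$ for all $\varepsilon\neq\emptyset$.

By Lemma 7.1, $\gamma\cup\mathrm{id}_e$ is $P$-elementary. Extend it to a $P$-elementary map defined on $a$, and let $a'$ be the image of $a$. Since $\rho$ is defined over $e$, we have $\rho(a',c)$. Moreover, $a'$ has the same type as $a_p$ over $\partial L^+\cup P$, so it realizes $p$.

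The fibre $\{x:\rho(x,c)\}$ therefore contains realizations of uncountably many $L^-$-types. It is $(r-1)$-co-analyzable, which contradicts the minimality of $r$. Hence $(\mathrm A_n)$ holds. ∎

This completes the proofs of Theorems A and B.
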